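\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{defin}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem*{thmA}{Theorem A}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\f}{\mathfrak{f}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Maj}{\mathfrak{M}}
\newcommand{\Min}{\mathfrak{m}}
\newcommand{\Sing}{\mathfrak{S}}
\newcommand{\Ent}{\mathbf{H}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\io}{\iota}
\DeclareMathOperator{\rk}{rk}
\numberwithin{equation}{section}

\begin{document}
\title{Diophantine equations in the primes with quasi-polynomial rank}
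\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\p$ be a system of $r$ integral polynomials of degree $d$ whose Birch rank is at least $\exp(C(\log 2rd)^2)$. We prove the Hardy--Littlewood formula for the number of prime solutions of $\p(x)=s$ for almost all $s$, with a power saving in the size of the exceptional set. When $\p$ is a sum of two such systems in separate variables, we obtain a local to global principle for prime solutions for every $s$. Earlier theorems on prime solutions of general equations need a rank that is exponential in $d$. In place of Weyl differencing we use an entropy estimate for the digits of polynomial values in a random base.
\end{abstract}

\maketitle

\section{Background and main results}

Fix a system $\p=(\p_1,\dots,\p_r)$ of integral polynomials of degree $d\ge2$ in $n$ variables, and put $D=dr$. We are interested in the solutions of $\p(x)=s$, for $s\in\Z^r$, all of whose coordinates are prime. Write $\f$ for the system of leading forms of $\p$. The Birch rank $\B(\p)=\B(\f)$ is the codimension of the set of $x\in\C^n$ at which the Jacobian matrix of $\f$ has rank less than $r$.

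Cook and Magyar \cite{CM} showed that the prime solutions obey the Hardy--Littlewood formula once $\B(\p)$ is large in terms of $r$ and $d$. Their bound is of tower type, and they expected an exponential one to suffice. This was confirmed by Yamagishi \cite{Yam} for one form and by Liu and Zhao \cite{LZ} for systems, with bounds of the shape $d^{O(1)}4^d$ for fixed $r$; see Liu and Xie \cite{LX} for differing degrees. Recently Diao and Yamagishi \cite{DY} treated a nonsingular form of degree $d\geq 4$ in $n\ge24d^42^d$ variables.

The factor $2^d$ comes from differencing, and is present for integer solutions too. Birch \cite{Bi} requires $\B>(d-1)2^d$ for one form, which Diao and Wurzinger \cite{DW} have lowered to $\B\ge2^{d+1}-3$. One can save variables by asking only for almost all $s$, as was done for systems of quadratic forms in \cite{HP,PSW}, or by asking for prime values of $\p$. The dependence on $d$ in this approach is still exponential: Destagnol and Sofos \cite{DS} obtain prime values at integer arguments when $\B>(d-1)2^{d-1}$. Over $\mathbb F_q(t)$, with $q$ large and characteristic greater than $d$, Hase-Liu \cite{HL} has reached $O(d^2)$ variables. His method relies on the fact that all the exponential sums are complete in that setting.

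The aim of this paper is to find prime solutions with a rank far below $2^d$. Fix a smooth function $\omega\ge0$ with compact support in $(0,1)$. Let $\vartheta(x)=\log x$ if $x$ is a positive prime, and $\vartheta(x)=0$ otherwise. For a vector $x$ we write $\omega(x)=\omega(x_1)\cdots\omega(x_n)$, and likewise for $\vartheta$ and for the von Mangoldt function $\Lambda$. Our counting function is
\[
\M_{\p,s}(N)=\sum_{\p(x)=s}\vartheta(x)\,\omega(x/N).
\]
With $\U_p$ denoting the $p$-adic units, the local factors are
\[
\mu_p(s)=\lim_{t\to\infty}p^{tr}\,\Pr_{x\in\U_p^n}\big(\p(x)\equiv s \bmod p^t\big),\qquad \Sing(s)=\prod_p\mu_p(s),
\]
and the density $\mu_\infty$ on $\R^r$ of the image of the measure $\omega(x)\,dx$ under $\f$. Under the hypothesis below the product converges absolutely and uniformly, and $\mu_\infty$ is continuous.

\begin{thm}\label{main}
There is an absolute constant $C$ such that the following holds with
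\[
\chi(r,d)=\exp\big(C(\log 2rd)^2\big).
\]
If $\B(\p)\ge\chi(r,d)$, then there is a $\delta>0$ such that, for every $A>0$,
\[
\M_{\p,s}(N)=\Sing(s)\,\mu_\infty(N^{-d}s)\,N^{n-D}+O\big(N^{n-D}(\log N)^{-A}\big)+E_s,
\qquad \sum_{s\in\Z^r}|E_s|\ll N^{n-\delta}.
\]
In particular the formula holds without the term $E_s$ for all but $O(N^{D-\delta/2})$ vectors $s$. Moreover $\Sing(s)>0$ if $\p(x)=s$ has a nonsingular solution in $\U_p^n$ for every $p$.
\end{thm}

The number of relevant $s$ has order $N^D$. The factor $\mu_\infty(t)$ is positive if $\f(x)=t$ has a nonsingular real solution with $\omega(x)>0$. For one equation the rank required is $d^{O(\log d)}$, and nothing else is assumed about the shape of the polynomial.

When the variables fall into two groups that do not interact, we can solve the equation for every $s$.

\begin{thm}\label{split}
Suppose that $x=(y,z)$ and $\p(x)=\p'(y)+\p''(z)$, where $\p'$ and $\p''$ are systems of $r$ polynomials of degree $d$, each of Birch rank at least $\chi(r,d)$. Then, uniformly in $s\in\Z^r$,
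\[
\M_{\p,s}(N)\ge\big(\Sing(s)\,\mu_\infty(N^{-d}s)-o(1)\big)N^{n-D}.
\]
In particular, let $s$ be fixed. If $\p(x)=s$ has a nonsingular solution in $\U_p^n$ for every $p$, and $\f(x)=0$ has a nonsingular solution in positive reals, then $\p(x)=s$ has $\gg N^{n-D}(\log N)^{-n}$ solutions in primes not exceeding $N$.
\end{thm}

Thus the equation $F(y)=G(z)$, for any two nonsingular forms of degree $d$ in at least $\chi(1,d)$ variables each, satisfies a local to global principle in the primes. Theorem \ref{main} also gives a statement of Waring--Goldbach type for a general form.

\begin{cor}\label{waring}
Let $\f$ be a nonsingular integral form of degree $d$ in $n\ge\chi(1,d)$ variables which is positive somewhere on $(0,\infty)^n$. The positive integers that lie in $\f(\U_p^n)$ for every $p$ have positive lower density, and all but $o(X)$ of those up to $X$ are values of $\f$ at prime arguments.
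\end{cor}

Finally we have the Bateman--Horn formula with both the arguments and the values prime.

\begin{cor}\label{BH}
If $\B(\p)\ge\chi(r,d)$, then
\[
\lim_{N\to\infty}N^{-n}\sum_x\vartheta(x)\,\omega(x/N)\,\vartheta(\p(x))
=\prod_p\frac{\Pr_{x\in\U_p^n}(\p(x)\in\U_p^r)}{(1-1/p)^r}\int_{\f(x)\in(0,\infty)^r}\omega(x)\,dx .
\]
\end{cor}

The results of \cite{CM,Yam,LZ,DY} apply to an individual equation, with no exceptional set. We do not prove that much for a general $\p$ of quasi-polynomial rank, and that problem remains open.

\section{Overview}

For almost all $s$ one does not need a strong bound for each exponential sum. It is enough to know that certain auxiliary polynomial maps take nearly as many values as their size allows. We measure this by entropy.

Let $G$ be a polynomial of degree $i$ and large rank, and let $w$ be a random vector of size $N$. In units of $\log N$ the entropy of $G(w)$ ought to be $i$. One unit is easy to obtain from Hensel's lemma. To find the others, take a small random prime $q$ and write $w=w(q)$, where $w(t)$ is a polynomial whose top coefficient $v$ is much larger than the rest. The $k$th digit of $G(w)$ in base $q$ is then, up to a carry, the $k$th coefficient of $G(w(t))$ reduced modulo $q$. These coefficients do not involve $q$, so each digit inherits its share of the entropy of the corresponding coefficient. As polynomials in $v$, the coefficients have degrees spread evenly over $0,1,\dots,i-1$. Hence the proportion $\epsilon(i)$ of missing entropy obeys a recursion of the form
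\[
\epsilon(i)\le\frac1i\sum_{j=1}^{i-1}\epsilon'(j),
\]
where $\epsilon'$ refers to the larger system formed by the coefficients. After $O(\log 2rd)$ steps the loss is negligible. Each step multiplies the number of polynomials by $(2rd)^{O(1)}$, and this is the origin of $\chi(r,d)$.

The use of one short random seed for many successive blocks comes from the theory of randomness extractors, see Nisan and Zuckerman \cite{NZ}. Evaluating a polynomial at a random point is reminiscent of the merger of Dvir and Wigderson \cite{DvW}.

The prime weights cause a separate difficulty. In \cite{CM,LZ,DY} a few variables are set aside to give a saving on the minor arcs. This leaves terms of lower degree about whose rank nothing is known. Differencing removes such terms, but our entropy estimate cannot tolerate them, and regularizing them as in \cite{CM} is far too expensive. We therefore apply Vaughan's identity to every variable. Two applications of the Cauchy--Schwarz inequality lead to a system of $4r$ polynomials of the shape $\p(m_1w_1,\dots,m_nw_n)$, in which each variable of type I receives four independent copies. This system has large rank however the variables are divided between the two types. The forms $\f(m_1w_1,\dots,m_nw_n)$ and their rank were used by Yamagishi \cite{Yam}. Here the factors $m_\io,w_\io$ have unrelated sizes, and we deal with this by giving them different numbers of digits.

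The entropy estimate, applied to the restriction of this system to short lines, controls the minor arcs once a small set of points has been discarded. A duality argument of Hal\'asz--Montgomery type \cite{Mon} shows that the discarded points do not disturb the major arcs.

\subsection{Outline and notation}
Section 3 contains the algebra and Section 4 the entropy estimate. In Section 5 we bound complete sums and oscillatory integrals with a loss polynomial in the degree. The minor arcs are treated in Section 6 and the major arcs in Section 7. The proofs are completed in Section 8.

We write $L=\log N$, $e(z)=e^{2\pi iz}$ and $m\circ w=(m_1w_1,\dots,m_nw_n)$. The symbol $\E$ denotes an average, $|\cdot|$ the maximum norm, and $\|\cdot\|$ the distance to the nearest integer vector. The coefficient of $t^k$ in $P$ is $[t^k]P$. The Fourier transform on $\Z^R$ is $\widehat\Phi(\alpha)=\sum_s\Phi(s)e(\alpha\cdot s)$. Implied constants may depend on the fixed polynomials and smooth functions in question, and on $A$.

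\section{Two lemmas on rank}

For a system $F$ of $R$ complex forms of the same degree, at least $2$, let $\rk(F)$ be the least codimension of $\{\nabla(\la\cdot F)=0\}$ as $\la$ runs over $\C^R\setminus\{0\}$. We use two standard facts.

\begin{itemize}
\item If $V$ is defined by homogeneous equations and $W$ is a linear subspace, then the codimension of $V$ is at least the codimension of $V\cap W$ in $W$.
\item The union of an algebraic family of varieties of codimension at least $B$, indexed by $\mathbb P^{R-1}$, has codimension at least $B-R+1$.
\end{itemize}
The second gives $\B(F)\le\rk(F)\le\B(F)+R-1$. Also, setting $x_1=0$ in a form lowers $\rk$ by at most $2$, since a singular point of the restriction at which $\partial_1F$ vanishes is a singular point of $F$.

\begin{lemma}\label{product}
If $\la\in\C^r$ is nonzero, then the set of $(m,w)\in\C^{2n}$ at which the gradient of $\la\cdot\f(m\circ w)$ with respect to $w$ vanishes has codimension at least $\B(\f)/2$.
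\end{lemma}

\begin{proof}
Consider the points where a given set of $j$ coordinates of $m$ vanish and the others do not. There the condition says that $m\circ w$ is a singular point of the restriction of $\la\cdot\f$ to the corresponding coordinate subspace. This part of the set has codimension at least $j+\max(0,\B(\f)-2j)\ge\B(\f)/2$.
\end{proof}

A \emph{graded list} $\G$ is a finite list of polynomials $G_c(a;w)$, in parameters $a$ and variables $w$, each with an integer \emph{grade} $d_c\ge\max(1,\deg_wG_c)$. Fix an integer $K\ge1$. The \emph{derived list} $\G'$ consists of the polynomials
\begin{equation}\label{derived}
[t^k]\,G_c\big(a;\ u_0+u_1t+\dots+u_{K^2-1}t^{K^2-1}+wt^{K^2}\big),\qquad K^2\le k<d_cK^2 .
\end{equation}
The grade of \eqref{derived} is $\lfloor k/K^2\rfloor$, and the parameters of $\G'$ are $a$ and the vectors $u_j$.

\begin{defin}
A graded list is independent if the rows of its Jacobian matrix with respect to $w$ are linearly independent at some point $(a,w)$. It is $\ell$-independent if it and its first $\ell-1$ iterated derived lists are independent. Every list is $0$-independent.
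\end{defin}

A sublist of an $\ell$-independent list is $\ell$-independent. If a list becomes $\ell$-independent when some parameters are given complex values, then it is $\ell$-independent.

\begin{lemma}\label{indep}
Let $G_1,\dots,G_R\in\C[w]$ have degree $d$, and give each of them the grade $d$. If their leading forms $F$ satisfy $\rk(F)\ge R(dK^2)^\ell$, then this list is $\ell$-independent.
\end{lemma}

\begin{proof}
Fix $0\le j<\ell$. The $j$th derived list has at most $R(dK^2)^j$ members. They are of the form $[t^{k}]G_c(X)$, where now $t=(t_1,\dots,t_j)$, $k$ is a multi-index, and
\[
X=u^{(1)}(t_1)+t_1^{K^2}\Big(u^{(2)}(t_2)+t_2^{K^2}\big(\cdots+t_j^{K^2}w\big)\Big)=\sum_\epsilon y_\epsilon t^\epsilon .
\]
The $y_\epsilon$ are separate vectors of indeterminates, and $w=y_{\epsilon^*}$ with $\epsilon^*=(K^2,\dots,K^2)$.

If a member has grade $i$, then its index $k$ is a sum of $d$ of the exponents $\epsilon$, exactly $i$ of which equal $\epsilon^*$. This follows by induction on $j$. Indeed, suppose that the member comes from one of grade $i_0>i$, and write $k_j=iK^2+k'$ with $0\le k'<K^2$. Of the $i_0$ copies of the previous top exponent, extend $i$ by the entry $K^2$ and one by $k'$. Extend all the other exponents by $0$.

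The gradient of $[t^k]G_c(X)$ in $w$ is $[t^{k-\epsilon^*}]\nabla G_c(X)$. By looking at the terms of top degree in the minors, we may replace $G_c$ by $F_c$. For a nonzero vector $\la=(\la_{c,k})$ indexed by the members of the list, let
\[
V_\la=\Big\{y:\ \sum_{c,k}\la_{c,k}[t^{k-\epsilon^*}]\nabla F_c(X)=0\Big\}.
\]
On the linear subspace where $y_\epsilon=\xi_\epsilon x$ for given scalars $\xi_\epsilon$, the sum equals $\nabla(\la'\cdot F)(x)$, with
\[
\la'_c=\sum_k\la_{c,k}\,[t^{k-\epsilon^*}]\Big(\sum_\epsilon\xi_\epsilon t^\epsilon\Big)^{d-1}.
\]
The coefficients extracted here are nonzero polynomials in $\xi$ by the previous paragraph, and for different $k$ they have no monomial in common. So $\xi$ can be chosen with $\la'\ne0$. It follows that $V_\la$ has codimension at least $\rk(F)$. The union of all the $V_\la$ therefore has positive codimension, and outside it the gradients are linearly independent.
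\end{proof}

\section{An entropy estimate}

In this section $N$ tends to infinity along a sequence. Random variables depend on $N$, while polynomials, exponents and the lengths of tuples do not. Shannon entropy $\Ent$ and mutual information $\mathbf I$ are taken to the base $N$.

\begin{defin}
A random integer vector $y=(y_i)$ is full, with sizes $\sigma_i>0$, if $|y_i|\le N^{\sigma_i+o(1)}$ always, and each value of $y$ has probability at most $N^{-\sum\sigma_i+o(1)}$.
\end{defin}

A full vector has entropy $\sum\sigma_i+o(1)$, and any subset of its coordinates is full. A fixed nonzero polynomial vanishes at a full vector with probability $o(1)$, by the trivial bound for the number of its zeros in a box.

\begin{lemma}\label{digits}
Let $y$ be full with sizes $\sigma_i$, and let $b>0$. Suppose that integers $e_i\ge0$ and numbers $\sigma_{i,j}>0$ satisfy
\[
b\le\sigma_{i,j}\le\sigma_i-jb\quad(0\le j<e_i),\qquad \sigma_{i,e_i}=\sigma_i-e_ib .
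\]
Let $q$ be a uniformly random prime in $(N^b,2N^b]$, independent of $y$. On a larger probability space there are integers $y_{i,j}$, which we call digits, such that $y_i=\sum_{j\le e_i}y_{i,j}q^j$ and $(q,(y_{i,j}))$ is full with sizes $b,\sigma_{i,j}$.
\end{lemma}

\begin{proof}
For $j=0,\dots,e_i-1$ in turn, choose $y_{i,j}$ uniformly from the integers of $[0,2N^{\sigma_{i,j}}]$ in the required class modulo $q$. There are $\gg N^{\sigma_{i,j}-b}$ choices. The last digit is then determined, and is at most $N^{\sigma_i-e_ib+o(1)}$ in absolute value. Since $q$ and the digits determine $y$, the bound for the probabilities follows by multiplication.
\end{proof}

The \emph{ordinary expansion} of $y_i$ is the one with $e_i=\lceil\sigma_i/b\rceil-1$ and $\sigma_{i,j}=b$ for $j<e_i$. All of its digits have size at most $b$.

\begin{lemma}\label{read}
Let $(q,y)$ be full, where $q\in(N^b,2N^b]$ is a prime of size $b$, and let $u$ be a subset of the coordinates of $y$. Let $G_c(t)=\sum_kG_{c,k}t^k$ be finitely many polynomials whose coefficients are integer valued functions of $y$, and are functions of $u$ when $k<k_0$. Arrange the pairs $(c,k)$ with $k_0\le k<k_c$ in order of non-decreasing $k$, and let $Y_{c,k}$ consist of $u$ and the coefficients that precede $G_{c,k}$. If $|G_{c,k}|\le N^{(z_k-1)b+o(1)}$ for these pairs, with fixed positive integers $z_k$, then
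\[
\Ent\big((G_c(q))_c\mid u,q\big)\ge\sum_{(c,k)}\frac{\Ent(G_{c,k}\mid Y_{c,k})}{z_k}-o(1).
\]
\end{lemma}

\begin{proof}
The residue $\lfloor G_c(q)/q^k\rfloor\bmod q$ equals $G_{c,k}\bmod q$ plus a function of $(Y_{c,k},q)$. The residues attached to the preceding pairs are also functions of $(Y_{c,k},q)$. By the chain rule, the left side is at least
\[
\sum_{(c,k)}\Ent(G_{c,k}\bmod q\mid Y_{c,k},q).
\]
Fix a pair, and write $X,Y,z$ for $G_{c,k},Y_{c,k},z_k$. Let $q_1,\dots,q_z$ be copies of $q$ that are conditionally independent given $y$. Fullness gives $\mathbf I(y;q)=o(1)$, so that $\mathbf I(y;q_1,\dots,q_z)\le z\,\mathbf I(y;q)=o(1)$. The probability that $q_1=q_2$ is at most the largest probability of a value of $(q,y)$ times the number of values of $y$, which is $N^{-b+o(1)}$. When the $q_j$ are distinct, $X$ is determined by its residues modulo them. Hence
\[
\Ent(X\mid Y)\le\Ent(X\mid Y,q_1,\dots,q_z)+o(1)\le z\,\Ent(X\bmod q\mid Y,q)+o(1).\qedhere
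\]
\end{proof}

\begin{prop}\label{entropy}
Put $\eta=(2d+2)/K$. Let $\G$ be an $\ell$-independent graded list of integral polynomials of total degree at most $2d$. If $(a,w)$ is full and every coordinate of $w$ has size $\sigma$, then
\[
\Ent\big(\G(a;w)\mid a\big)\ge\sigma\sum_cd_c\big(1-2^{-\ell}d_c-\ell\eta\big)-o(1).
\]
\end{prop}

\begin{proof}
We use induction on $\ell$, the case $\ell=0$ being trivial. Let $\ell\ge1$, let $R$ be the length of the list, and let $M$ be the number of coordinates of $w$. Put $b=\sigma/(K^2+K)$ and apply Lemma \ref{digits}. Use the ordinary expansion $a=a(q)$ for the parameters, and write
\[
w=w(q),\qquad w(t)=u_0+\dots+u_{K^2-1}t^{K^2-1}+vt^{K^2},
\]
where the $u_j$ have size $b$ and $v$ has size $Kb$. Let $u$ consist of all the digits other than $v$. Since $(u,q)$ determines $a$ and $\G\bmod q^{K^2}$,
\begin{equation}\label{two}
\Ent(\G\mid a)\ge\Ent\big(\G\bmod q^{K^2}\mid a,q\big)+\Ent(\G\mid u,q).
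\end{equation}

Some $R\times R$ minor of the Jacobian matrix is a nonzero polynomial. With probability $1-o(1)$ its value is a nonzero integer of size $N^{O(1)}$, and is not divisible by the independent prime $q$. In that event Hensel's lemma shows that $a$, $q$, $w\bmod q$ and $\G\bmod q^{K^2}$ leave at most $q^{(K^2-1)(M-R)}$ possibilities for $w\bmod q^{K^2}$. On the other hand
\[
\Ent(w\bmod q^{K^2}\mid a,q)\ge\Ent(w\mid a)-MKb-o(1)=MK^2b-o(1).
\]
So the first term in \eqref{two} is at least $R(K^2-1)b-o(1)$.

For the second term let $G_{c,k}=[t^k]G_c(a(t);w(t))$. This is a function of $u$ if $k<K^2$. The $G_{c,k}$ with $K^2\le k<d_cK^2$ form a graded list with parameters $u$, variables $v$, and grades $j=\lfloor k/K^2\rfloor$. It becomes $\G'$ when the non-constant coefficients of $a(t)$ are set to zero, and so it is $(\ell-1)$-independent. Lemma \ref{read} applies with $z_k=jK+2d+1$.

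Put $x_j=1-2^{1-\ell}j-(\ell-1)\eta$. For each $j_0$, apply the induction hypothesis to the sublist of grades at most $j_0$. By the chain rule this gives
\[
\sum_{(c,k):\ j\le j_0}\big(\Ent(G_{c,k}\mid Y_{c,k})-Kb\,jx_j\big)\ge-o(1).
\]
The weights $1/z_k$ decrease with $j$, so partial summation yields
\[
\Ent(\G\mid u,q)\ge b\sum_{(c,k)}\frac{jK\,x_j}{jK+2d+1}-o(1)
\ge b\sum_{(c,k)}\Big(1-2^{1-\ell}j-\ell\eta+\frac1K\Big)-o(1).
\]
Here we used that $\theta x\ge x-(1-\theta)$ when $x\le1$ and $0\le\theta\le1$.

For each $c$ there are $K^2$ pairs of each grade $j=1,\dots,d_c-1$. Also $K^2-1\ge K^2(1-\ell\eta+1/K)$. Adding the two terms in \eqref{two}, we obtain
\[
\Ent(\G\mid a)\ge K^2b\sum_cd_c\Big(1-2^{-\ell}d_c-\ell\eta+\frac1K\Big)-o(1).
\]
As $K^2b=\sigma K/(K+1)$, the same elementary inequality completes the induction.
\end{proof}

\section{Complete sums and oscillatory integrals}

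Birch's bounds for complete sums lose a factor $2^d$, so they must be replaced as well. For prime moduli we use the following consequence of Deligne's work.

\begin{thmA}[Katz \cite{Ka}; see also \cite{HL}]
Let $P\in\mathbb F_p[y_1,\dots,y_M]$ have degree $k$, with $2\le k<p$. If the gradient of the leading form of $P$ vanishes on a variety of codimension at least $B$, then $|\E_y\,e(P(y)/p)|\ll_{k,M}p^{-B/2}$.
\end{thmA}

For prime powers and for the real place we need a sublevel set estimate. Sharper bounds for the complete sums of one form are due to Nguyen, see \cite{DY}. We need uniformity in the terms of lower degree, and give a direct argument.

\begin{lemma}\label{sublevel}
Let $g_i$ be finitely many integral forms of degree $k\ge1$ in $M$ variables whose common zeros have codimension at least $B$, a positive integer. Let $\tilde g_i$ be obtained from $g_i$ by adding terms of lower degree with coefficients in $\Z_p$. For $0<\eps\le1$, the set of points of $\Z_p^M$ where all $|\tilde g_i|_p\le\eps$ has measure $O(\eps^{B/8k})$, uniformly in $p$ and in the added terms. The same holds on a fixed box in $\R^M$, if the added terms have bounded real coefficients.
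\end{lemma}

\begin{proof}
After a unimodular change of variables, and on passing to integral linear combinations, we may suppose that $g_1,\dots,g_B$ have no nontrivial common zero on the subspace of the first $B$ coordinates $y$. Denote their restrictions by $g_1(y),\dots,g_B(y)$. Then $\Q[y]$ is a free module over $\Q[g_1,\dots,g_B]$, with a basis of $k^B$ monomials $y^a$.

Fix the remaining coordinates. The products $y^a\tilde g_1^{b_1}\cdots\tilde g_B^{b_B}$ of degree at most $4kB$ form a basis for the polynomials in $y$ of at most that degree. Their matrix in terms of the monomials has bounded entries, and its determinant is a fixed nonzero integer. So its inverse is bounded. The number of these products with $\sum b_i<B$ is at most $k^B\binom{2B-1}{B}<(4k)^B$. Hence there is a polynomial $\Psi$, of degree at most $4k$ in each variable and with largest coefficient of absolute value $1$, whose expansion involves only products with $\sum b_i\ge B$. On the set in question $|\Psi|\ll\eps^B$.

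For a polynomial in one variable of degree at most $4k$, factorization and H\"older's inequality show that the integral of its absolute value to the power $-1/8k$ is bounded by a constant times the same power of its largest coefficient. The constant does not depend on $p$. Applying this to each variable in turn gives $\int|\Psi|^{-1/8k}\ll1$, and the lemma follows from Markov's inequality.
\end{proof}

\begin{lemma}\label{local}
Let $F$ be a system of $R$ integral forms of degree $k\ge2$, and suppose that $\B(F)\ge30\kappa Rk$ for a positive integer $\kappa$.
\begin{enumerate}
\item If $a\in\Z^R$, $\gcd(a,q)=1$, and $Y$ is any integral polynomial of degree less than $k$, then $\E_{y\bmod q}\,e\big((a\cdot F(y)+Y(y))/q\big)\ll q^{-\kappa}$, uniformly in $a$ and $Y$.
\item If $\psi$ is smooth and compactly supported, then $\int\psi(y)e(\beta\cdot F(y))\,dy\ll(1+|\beta|)^{-\kappa}$.
\end{enumerate}
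\end{lemma}

\begin{proof}
For (1) it suffices, by the Chinese remainder theorem, to obtain $O(q^{-5\kappa/4})$ when $q=p^t$. If $t=1$ this follows from Theorem A, as the Birch rank is unchanged on reduction modulo a large prime. Let $t\ge2$. One coordinate of $a$ is a unit, so $a\cdot F+Y=a\cdot\tilde F$ for a system $\tilde F$ over $\Z_p$ with leading forms $F$. On summing over classes modulo $p^{\lceil t/2\rceil}$, we bound the average by the probability that $\nabla(a\cdot\tilde F)\equiv0\bmod p^{\lfloor t/2\rfloor}$. At such a point all $R\times R$ minors of the Jacobian matrix of $\tilde F$ vanish to the same modulus. Apply Lemma \ref{sublevel} to these minors, in degree $R(k-1)$. Since $\lfloor t/2\rfloor\ge t/3$, the probability is $O(q^{-5\kappa/4})$.

For (2), let $|\beta|\ge1$ and take a smooth partition of unity into cubes of side $\rho=|\beta|^{-1/3}$. If a cube contains a point with $|\nabla(\beta\cdot F)|\le\rho|\beta|$, then all the minors are $O(\rho)$ throughout it. Such cubes have total measure $O(|\beta|^{-\kappa})$ by Lemma \ref{sublevel}. After rescaling any other cube to unit size, the phase is $|\beta|^{1/3}$ times a function with gradient $\gg1$ and bounded higher derivatives. Repeated integration by parts saves any power of $|\beta|$ there.
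\end{proof}

\section{The minor arcs}

From now on $\B(\p)\ge\chi(r,d)$, with $C$ sufficiently large. The \emph{height} of $\alpha\in\R^k/\Z^k$ is
\[
\min_{q\ge1}\ \max\big(q,\ N^d\|q\alpha\|\big).
\]
The major arcs $\Maj(Q)$ are the points of height at most $Q$, and the minor arcs $\Min(Q)$ are the remaining points. The dimension $k$ will be clear from the context. The measure of $\Maj(Q)$ is $O(Q^{k+1}N^{-kd})$, and $\Maj(Q)-\Maj(Q)\subseteq\Maj(2Q^2)$. Put
\[
S(\alpha)=\sum_x\Lambda(x)\,\omega(x/N)\,e(\alpha\cdot\p(x)),\qquad R=4r,\qquad\gamma=\frac1{1000r},\qquad T=N^\gamma .
\]
Fix $C_0$ so large that $|\p(x)|,|\f(x)|\le C_0N^d$ on $[0,N]^n$. The goal of this section is the following.

\begin{prop}\label{minor}
There are constants $0<\delta_0\le\gamma$ and $\delta>0$ such that
\begin{equation}\label{l1minor}
\sum_{|s|\le C_0N^d}\Big|\int_{\Min(N^{\delta_0})}S(\alpha)e(-\alpha\cdot s)\,d\alpha\Big|\ll N^{n-\delta}.
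\end{equation}
Moreover, if $\alpha$ has height $Q\le T$, then
\begin{equation}\label{prune}
S(\alpha)\ll N^nL^{2n}Q^{-r-2}.
\end{equation}
\end{prop}

\subsection{An auxiliary system}
Let $\{1,\dots,n\}=I\cup J$ be a partition. Let $1\le M_\io\le N^{9/10}$, with $M_\io\ge N^{1/10}$ for $\io\in J$, and put $W_\io=N/M_\io$. In what follows $i,j\in\{0,1\}$. For $\io\in I$ we introduce eight variables $m_\io^{ij},w_\io^{ij}$. For $\io\in J$ we introduce four variables $m_\io^i,w_\io^j$, and set $m_\io^{ij}=m_\io^i$, $w_\io^{ij}=w_\io^j$. The auxiliary system is
\[
P(m,w)=\big(\p(m^{ij}\circ w^{ij})\big)_{i,j}.
\]
It consists of $R$ polynomials of degree $2d$. If all the variables outside one pair $(m^{ij},w^{ij})$ are set to zero, the other three products $m\circ w$ vanish. So Lemma \ref{product} gives
\begin{equation}\label{rankP}
\B(P)\ge\B(\p)/2-R.
\end{equation}

Let $\psi_\io$ be real, smooth, compactly supported functions taken from a fixed finite set. For $\io\in I$ let $\la_\io:\Z\to[-1,1]$ be supported in $[M_\io,2M_\io)$. Define
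\[
\Omega(m,w)=\prod_{\io\in J}\prod_i\psi_\io\Big(\frac{m^i_\io}{M_\io}\Big)\psi_\io\Big(\frac{w_\io^i}{W_\io}\Big)
\prod_{\io\in I}\prod_{i,j}\la_\io(m_\io^{ij})\,\psi_\io\Big(\frac{m_\io^{ij}w_\io^{ij}}N\Big)
\]
and, for $s\in\Z^R$,
\begin{equation}\label{nu}
\nu(s)=N^{-2|J|-4|I|}\sum_{P(m,w)=s}\Omega(m,w).
\end{equation}
All estimates below are uniform in the $M_\io$ and $\la_\io$.

\begin{lemma}\label{arcs}
If $\alpha$ has height $Q\le2T^6$, then $\widehat\nu(\alpha)\ll Q^{-R-8}$.
\end{lemma}

\begin{proof}
Write $\alpha=a/q+\beta$ with $\gcd(a,q)=1$ and $Q=\max(q,qN^d|\beta|)$. Fix the $m_\io^{ij}$ with $\io\in I$. Every other variable has a range of length $\gg N^{1/10}$. Split these into classes modulo $q$, replace sums by integrals, and replace $\p$ by $\f$ in the real phase. Up to an error $O(QN^{-1/10})$, this expresses $\widehat\nu(\alpha)$ as an average over the fixed $m$ of a bounded factor times $\mathcal S_m\mathcal I$. Here $\mathcal S_m$ is the average of $e(a\cdot P/q)$ over the other variables modulo $q$. The integral $\mathcal I$ has a fixed smooth weight and the phase $N^d\beta\cdot(\f(x^{ij}))_{i,j}$, where $x_\io^{ij}$ is a free variable for $\io\in I$ and is $m_\io^iw_\io^j$ for $\io\in J$.

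We turn each free variable into a product. If $\psi_*$ is a smooth probability density supported in $[1,2]$, then
\[
\int\psi(x)\Theta(x)\,dx=\iint\psi_*(m)\,m\,\psi(mw)\,\Theta(mw)\,dw\,dm
\]
for any continuous $\Theta$. So Lemma \ref{local}(2) and \eqref{rankP} give $\mathcal I\ll(1+N^d|\beta|)^{-R-9}$.

Similarly, for a function $\Theta$ modulo $q$ and $g=\gcd(m,q)$,
\[
\E_w\Theta(mw)=\frac q{\phi(q)}\sum_{c\bmod g}\E_{m',w}\ \mathbf 1_{\gcd(m',q)=1}\ e(cm'w/g)\,\Theta(m'w).
\]
By M\"obius inversion the indicator function is a combination of additive characters modulo $q$, with coefficients of total size $O(q^\eps)$. The extra phases have degree at most $2<2d$. Hence Lemma \ref{local}(1) gives $\mathcal S_m\ll q^{-R-9+\eps}\prod\gcd(m_\io^{ij},q)$, and the average of the last product is $O(q^\eps)$. Thus $\widehat\nu(\alpha)\ll Q^{-R-8}+QN^{-1/10}$. The second term is acceptable because $6\gamma(R+9)<1/10$.
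\end{proof}

\subsection{The auxiliary system on lines}
Attach to each variable $w$ a new variable $h$, with the same indices. Let $\X$ be the box of integer points $(m,w,h)$ in which the variables with index $\io$ satisfy
\[
M_\io\le m<2M_\io\ \ (\io\in I),\qquad |m|\le3M_\io\ \ (\io\in J),\qquad |w|\le3W_\io,\qquad 1\le h\le W_\io/T^2 .
\]
Write
\[
P(m,w+\tau h)=\sum_{\rho=0}^dG_\rho(m,w,h)\,\tau^\rho .
\]
On $\X$ we have $G_\rho\ll N^dT^{-2\rho}$. So the map $G=(G_0,\dots,G_d)$ takes its values in a box with $O(V)$ points, where $V=\prod_\rho(N^dT^{-2\rho})^R$. Call a point of $\X$ \emph{good} if the fibre of $G$ through it has at most $T^{1/2}|\X|/V$ points in $\X$.

\begin{lemma}\label{good}
There is a $\delta_1>0$ such that all but $O(N^{-\delta_1}|\X|)$ points of $\X$ are good.
\end{lemma}

\begin{proof}
Suppose not. Then along a sequence of $N$ the points that are not good have density $N^{-o(1)}$. We may assume that $I$ is fixed and that $M_\io=N^{\theta_\io+o(1)}$. Let $(m,w,h)$ be uniformly distributed on these points. Then $G$ takes at most $VT^{-1/2}$ values, so
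\begin{equation}\label{upper}
\Ent(G)\le R\sum_{\rho=0}^d(d-2\gamma\rho)-\frac\gamma2 .
\end{equation}
If $\theta_\io=0$, then $\io\in I$, and we replace each triple $(m,w,h)$ with this index by $(1,mw,mh)$. This does not change $G$, and increases probabilities by a factor of at most $N^{o(1)}$. The non-constant coordinates now form a full vector, with sizes $\theta_\io$, $1-\theta_\io$ and $1-\theta_\io-2\gamma$.

\smallskip\noindent\emph{Digits.} Put
\[
K=(2rd)^{12},\qquad\ell=\lceil10\log_2(2rd)\rceil,\qquad b=\frac{2\gamma}{K^2},\qquad E=\frac1b-K-1 ,
\]
and $e_\io=\max(0,\lceil\theta_\io/b\rceil-1)$. Then $E$ is an integer and $E-e_\io-K^2>0$. Write $w=w'+w''$ and $h=h'+h''$, where the coordinates of $w'$ and $h'$ are new independent random variables, uniform on the integers in
\[
[0,N^{b(K+E-e_\io)}]\qquad\text{and}\qquad[0,N^{b(K+E-e_\io-K^2)}]
\]
respectively. These exponents do not exceed the sizes of $w$ and $h$, so $(m,w',w'',h',h'')$ is full. Apply Lemma \ref{digits}. For $m,w'',h''$ use the ordinary expansion, and let $u$ consist of the resulting digits. For $w',h'$ use digits $y$ which all have size $Kb$. The digits are the coefficients of polynomials in $t$. Those for $m$, $w'$ and $h'$ with index $\io$ have degrees at most
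\[
e_\io,\qquad E-e_\io,\qquad E-e_\io-K^2 .
\]
Let $\G$ be the list of the components of
\[
[t^k]\,G_\rho\big(m(t),\,w'(t)+w''(t),\,h'(t)+h''(t)\big),\qquad0\le\rho\le d,\quad0\le k\le dE-\rho K^2 .
\]
We take $u$ as parameters and $y$ as variables, and give every member the grade $d$. The length of the list is $R_1=R\sum_\rho(dE-\rho K^2+1)=(2rd)^{O(1)}$.

\smallskip\noindent\emph{The list is $\ell$-independent.} The parts of degree $d$ in $y$ form a system $F$, consisting of the components of
\[
[\tau^\rho t^k]\,\f\big(m^{ij}(t)\circ(w'^{\,ij}(t)+\tau h'^{\,ij}(t))\big).
\]
For the moment regard all the coefficients of $m(t)$ as indeterminates, even when $\theta_\io=0$. Let $\la=(\la_{ij\rho k})$ be nonzero, with $\la_{ij\rho k}\in\C^r$, and choose $i,j$ for which some $\la_{ij\rho k}\ne0$. Set to zero all the polynomials that do not belong to this pair $i,j$. For given $\xi,\zeta\in\C$, put
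\[
m_\io^{ij}(t)=\bar m_\io(t+\xi)^{e_\io},\quad
w_\io'^{\,ij}(t)=\bar w_\io(t+\xi)^{E-e_\io},\quad
h_\io'^{\,ij}(t)=\zeta\bar w_\io(t+\xi)^{E-e_\io-K^2}.
\]
This defines a linear subspace with coordinates $(\bar m,\bar w)\in\C^{2n}$. On it $\la\cdot F$ equals $\la'\cdot\f(\bar m\circ\bar w)$, where
\[
\la'=\sum_{\rho,k}\la_{ij\rho k}\binom d\rho\binom{dE-\rho K^2}{k}\zeta^\rho\,\xi^{dE-\rho K^2-k}.
\]
The monomials in $\xi,\zeta$ are distinct, so we can arrange that $\la'\ne0$. By Lemma \ref{product}, the cone $\{\nabla_y(\la\cdot F)=0\}$ has codimension at least $\B(\p)/2$ in the space of $(m(t),y)$. The union of these cones over $\la$ has codimension at least $\B(\p)/2-R_1$. Hence for $m(t)$ in a nonempty Zariski open set, the forms $F$ in $y$ satisfy
\begin{equation}\label{choice}
\rk(F)\ge\B(\p)/2-R_1\ge R_1(dK^2)^\ell .
\end{equation}
The last inequality holds by the choice of $\chi(r,d)$. The constants $m_\io^{ij}$ with $\theta_\io=0$ may be taken nonzero, and then equal to $1$ by rescaling the corresponding coordinates of $y$. Lemma \ref{indep} now shows that $\G$ is $\ell$-independent.

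\smallskip\noindent\emph{Conclusion.} Apply Lemma \ref{read} with $k_0=0$ and $z_k=dK+2d+1$, and then Proposition \ref{entropy} with $\sigma=Kb$. This gives
\[
\Ent(G)\ge\frac{\Ent(\G\mid u)}{dK+2d+1}-o(1)\ge bR_1\big(1-2^{-\ell}d-(\ell+1)\eta\big)-o(1).
\]
Since $(K+1)b\le\eta$, we have
\[
R\sum_\rho(d-2\gamma\rho)-Rd(d+1)\eta\le bR_1\le Rd(d+1).
\]
So $\Ent(G)$ falls short of $R\sum_\rho(d-2\gamma\rho)$ by at most
\[
Rd(d+1)\big(2^{-\ell}d+(\ell+2)\eta\big)+o(1).
\]
Put $x=2rd\ge4$. Then $Rd(d+1)\le6rd^2$, $2^{-\ell}d\le x^{-9}/2$ and $(\ell+2)\eta\le9x^{-10}$. The shortfall is therefore at most $6rd^2/(5000x^2)+o(1)=0.3\gamma+o(1)$, which contradicts \eqref{upper}.
\end{proof}

\begin{lemma}\label{four}
Suppose that the $\psi_\io$ are supported in $[-3,3]$. There is a $\delta_2>0$ with the following property. If $Q\ge1$, and $\Phi\in\ell^2(\Z^R)$ satisfies $\widehat\Phi=0$ on $\Maj(Q)$, $\|\widehat\Phi\|_\infty\ll N^{Rd}$ and $\|\Phi\|_2^2\ll N^{Rd}$, then
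\[
\langle\nu,\Phi\rangle\ll Q^{-1}+N^{-\delta_2}(1+\|\Phi\|_\infty).
\]
\end{lemma}

\begin{proof}
Write $\Maj=\Maj(T^3)$ and $\Min=\Min(T^3)$. In \eqref{nu}, replace $w$ by $w+\tau h$ and average over $h$ as in $\X$ and over the integers $1\le\tau\le T$. We have $\Omega(m,w+\tau h)-\Omega(m,w)\ll1/T$. So if we define
\[
\nu_1(s)=N^{-2|J|-4|I|}\,\E_{h,\tau}\sum_{\substack{m,w:\ (m,w,h)\text{ good}\\ P(m,w+\tau h)=s}}\Omega(m,w),\qquad\nu_2=\nu-\nu_1,
\]
then Lemma \ref{good} gives
\begin{equation}\label{small}
\|\nu_2\|_1\ll T^{-1}+N^{-\delta_1}.
\end{equation}
Also $|\nu_2|\ll\nu^+$ pointwise, where $\nu^+$ is defined by \eqref{nu} with each $\la_\io$ equal to $1$ on $[M_\io,2M_\io)$, and each $\psi_\io$ nonnegative and equal to $1$ on $[-8,8]$.

Let $\Theta\in\ell^2(\Z^R)$, with $\widehat\Theta$ supported in $\Min$. By the Cauchy--Schwarz inequality and the definition of a good point,
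\[
|\langle\nu_1,\Theta\rangle|^2\ll\frac{T^{1/2}}V\sum_{g_0,\dots,g_d}\Big|\E_\tau\Theta\Big(\sum_\rho g_\rho\tau^\rho\Big)\Big|^2,
\]
where $g_\rho$ runs over a cube in $\Z^R$ of side $\asymp N^dT^{-2\rho}$. Extend the sum over $g_0$ to $\Z^R$, use Plancherel's theorem, and expand the square. The right side becomes
\[
\ll T^{1/2}N^{-Rd}\int_\Min|\widehat\Theta(\alpha)|^2\ \E_{\tau,\tau'}\big|\E_{g_1}e((\tau-\tau')\alpha\cdot g_1)\big|\,d\alpha .
\]
For $\alpha\in\Min$ and $\tau\ne\tau'$ we have $\|(\tau-\tau')\alpha\|>T^3N^{-d}$, so the average over $g_1$ is $O(1/T)$. The terms $\tau=\tau'$ also contribute $O(1/T)$. By duality,
\begin{equation}\label{nu1}
\int_\Min|\widehat\nu_1|^2\ll T^{-1/2}N^{-Rd}.
\end{equation}

Next let $\widehat\Theta$ be supported in $\Maj$. Then
\[
|\langle\nu_2,\Theta\rangle|^2\ll\|\nu_2\|_1\sum_s\nu^+(s)|\Theta(s)|^2\le\|\nu_2\|_1\,\|\Theta\|_2^2\int_{\Maj-\Maj}|\widehat{\nu^+}| .
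\]
The last integral is $O(N^{-Rd})$ by Lemma \ref{arcs} and a dyadic decomposition according to height. Hence
\begin{equation}\label{nu2}
\int_\Maj|\widehat\nu_2|^2\ll\|\nu_2\|_1N^{-Rd}.
\end{equation}

Finally,
\[
\langle\nu,\Phi\rangle=\int_\Maj\widehat\nu\,\overline{\widehat\Phi}+\langle\nu_2,\Phi\rangle+\int_\Min\widehat\nu_1\overline{\widehat\Phi}-\int_\Maj\widehat\nu_2\overline{\widehat\Phi}.
\]
The first term is $O(Q^{-1})$ by Lemma \ref{arcs}. The other three are bounded by \eqref{small}, \eqref{nu1} and \eqref{nu2}.
\end{proof}

\subsection{Proof of Proposition \ref{minor}}
Vaughan's identity \cite[\S13.4]{IK} states that
\[
\Lambda=\Lambda_{\le U}+\mu_{\le U}*\log-\mu_{\le U}*\Lambda_{\le U}*1+\mu_{>U}*\Lambda_{>U}*1 .
\]
We take $U=N^{1/10}$. The first term vanishes on the support of $\omega(x/N)$ when $N$ is large. In the second we write $\log(x/m)=\log(N/m)+\log(x/N)$. We split the first factor $m$ in each of the last three terms into dyadic ranges, treating $\mu_{\le U}*\Lambda_{\le U}$ as one factor. In the last term we separate $m$ from $w$ in $\omega(mw/N)$ by Mellin inversion. In this way the function $\Lambda(x)\omega(x/N)$ of one variable becomes a superposition, of total mass $O(L^2)$, of functions of the two types
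\begin{align*}
\text{(I)}\quad&\sum_{\substack{mw=x\\ M\le m<2M}}\la(m)\,\psi(x/N),&&1\le M\le N^{1/5},\\
\text{(II)}\quad&\sum_{\substack{mw=x\\ 1\le m\le2M,\ 1\le w\le N/M}}a(m)\,a'(w),&&N^{1/10}\le M\le N^{9/10}.
\end{align*}
Here $|\la|,|a|,|a'|\le1$, the function $\la$ is real, and $\psi$ is either $\omega$ or $\omega\log$.

Do this in every coordinate. Let $I$ and $J$ be the sets of coordinates of types I and II in a given term. For $\io\in J$ let $\psi_\io\ge0$ be equal to $1$ on $[0,2]$ and supported in $[-3,3]$. For any function $\varphi$ on $\Z^r$, the contribution of this term to $\sum_x\Lambda(x)\omega(x/N)\varphi(\p(x))$ has the form
\[
N^n\cdot N^{-|J|}\sum_{m_J,w_J}a(m_J)\,a'(w_J)\,\Psi(m_J,w_J)\prod_{\io\in J}\psi_\io\Big(\frac{m_\io}{M_\io}\Big)\psi_\io\Big(\frac{w_\io}{W_\io}\Big),
\]
with $|a|,|a'|\le1$ and
\[
\Psi(m_J,w_J)=N^{-|I|}\sum_{m_I,w_I}\varphi(\p(m\circ w))\prod_{\io\in I}\la_\io(m_\io)\psi_\io\Big(\frac{m_\io w_\io}N\Big).
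\]
Two applications of the Cauchy--Schwarz inequality remove $a$ and $a'$. They leave a weighted average of the product of the four values $\Psi(m_J^i,w_J^j)$, two of them conjugated. Each of these has its own sum over the variables of type I, so the weight that appears is $\Omega$. Therefore
\begin{equation}\label{box}
\sum_x\Lambda(x)\,\omega(x/N)\,\varphi(\p(x))\ll N^nL^{2n}\sup_\nu\Big|\sum_s\nu(s)\,\varphi(s^{00})\overline{\varphi(s^{01})\varphi(s^{10})}\varphi(s^{11})\Big|^{1/4}.
\end{equation}

If $\varphi(s)=e(\alpha\cdot s)$, the inner sum is $\widehat\nu(\alpha,-\alpha,-\alpha,\alpha)$. This frequency has the same height as $\alpha$, so \eqref{prune} follows from Lemma \ref{arcs}.

Now let $\delta_0=\min(\gamma,\delta_2/(4r+5))$ and $Q=N^{\delta_0}$. The integrals in \eqref{l1minor} are real, because $\Min(Q)$ is symmetric. Let $\varphi_0(s)$ be the sign of the integral for $|s|\le C_0N^d$, and zero elsewhere. Define a real function $\varphi$ by $\widehat\varphi=\widehat\varphi_0\mathbf 1_{\Min(Q)}$. With this choice the left sides of \eqref{l1minor} and \eqref{box} are equal. We have
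\[
\|\widehat\varphi\|_\infty\ll N^D,\qquad\|\varphi\|_2^2\ll N^D,\qquad\|\varphi\|_\infty\le1+\int_{\Maj(Q)}|\widehat\varphi_0|\ll Q^{r+1}.
\]
The Fourier transform of $\Phi=\varphi\otimes\varphi\otimes\varphi\otimes\varphi$ vanishes on $\Maj(Q)$. By Lemma \ref{four},
\[
\langle\nu,\Phi\rangle\ll Q^{-1}+N^{-\delta_2}Q^{4r+4}\ll Q^{-1}.
\]
This proves \eqref{l1minor} with $\delta=\delta_0/5$. \qed

\section{The major arcs}

For $\theta=a/q\in\Q^r/\Z^r$ with $\gcd(a,q)=1$, and for $\beta\in\R^r$, put
\[
\mathcal A(\theta)=\E_{x\in((\Z/q\Z)^\times)^n}\,e(\theta\cdot\p(x)),\qquad\mathcal J(\beta)=\int\omega(x)\,e(\beta\cdot\f(x))\,dx .
\]
Expanding the coprimality conditions in additive characters and using Lemma \ref{local}, we find that
\begin{equation}\label{decay}
\mathcal A(a/q)\ll q^{-r-3},\qquad\mathcal J(\beta)\ll(1+|\beta|)^{-r-3}.
\end{equation}
In particular $\mu_\infty(t)=\int\mathcal J(\beta)e(-\beta\cdot t)\,d\beta$ is continuous. It is supported in $|t|\le C_0$.

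\begin{lemma}\label{major}
For every $A>0$ we have, uniformly in $s$,
\[
\int_{\Maj(N^{\delta_0})}S(\alpha)e(-\alpha\cdot s)\,d\alpha=N^{n-D}\Big(\mu_\infty(N^{-d}s)\sum_\theta\mathcal A(\theta)e(-\theta\cdot s)+O(L^{-A})\Big).
\]
\end{lemma}

\begin{proof}
Let $Q_0=L^{2n+A}$. By \eqref{prune}, the points of height greater than $Q_0$ contribute $O(N^{n-D}L^{-A})$. The set $\Maj(Q_0)$ is the disjoint union of the boxes $\alpha=a/q+\beta$ with $q\le Q_0$ and $qN^d|\beta|\le Q_0$. On these the Siegel--Walfisz theorem \cite[\S5.9]{IK} and partial summation give
\[
S(a/q+\beta)=N^n\mathcal A(a/q)\,\mathcal J(N^d\beta)+O(N^nL^{-A'})
\]
for any fixed $A'$. We integrate this, with $A'$ sufficiently large. By \eqref{decay}, extending the sum over $q$ and the integral over $\beta$ to infinity costs $O(N^{n-D}/Q_0)$.
\end{proof}

\section{The singular series}

By orthogonality, $\mu_p(s)$ is the sum of $\mathcal A(\theta)e(-\theta\cdot s)$ over the $\theta$ whose denominator is a power of $p$. So \eqref{decay} shows that $\mu_p$ is continuous on $\Z_p^r$ and that $\mu_p=1+O(p^{-3})$. The Chinese remainder theorem then gives the absolutely convergent expansion
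\begin{equation}\label{series}
\Sing(s)=\sum_\theta\mathcal A(\theta)e(-\theta\cdot s).
\end{equation}
In particular $\Sing$ is bounded and has mean value $1$.

\begin{proof}[Proof of Theorem \ref{main}]
If $|s|>C_0N^d$, both $\M_{\p,s}(N)$ and the main term vanish, and we put $E_s=0$. For the other $s$ we replace $\vartheta$ by $\Lambda$. The errors so introduced add up to $O(N^{n-1/3})$ over all $s$. The formula now follows from \eqref{l1minor}, Lemma \ref{major} and \eqref{series}. By Hensel's lemma, $\mu_p(s)>0$ if there is a nonsingular solution in $\U_p^n$.
\end{proof}

Write $\M^*_{\p,s}$ for the main term in Theorem \ref{main}. It satisfies $0\le\M^*_{\p,s}\ll N^{n-D}$, and we have shown that
\begin{equation}\label{l1}
\sum_s|\M_{\p,s}(N)-\M^*_{\p,s}|\ll N^nL^{-A}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{split}]
We have $\B(\p)\ge\B(\p')$, so the local factors of $\p$ have the properties found above. For nonnegative numbers,
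\[
XY\ge\min(X,X^*)\min(Y,Y^*)\ge X^*Y^*-X^*|Y-Y^*|-Y^*|X-X^*| .
\]
Together with \eqref{l1} for $\p'$ and $\p''$, this gives
\[
\M_{\p,s}(N)=\sum_v\M_{\p',v}(N)\M_{\p'',s-v}(N)\ge\sum_v\M^*_{\p',v}\M^*_{\p'',s-v}-O(N^{n-D}L^{-A}).
\]
Insert \eqref{series} for both systems. For a fixed rational $\theta$, the sum
\[
N^{-D}\sum_ve(\theta\cdot v)\,\mu_\infty'(N^{-d}v)\,\mu''_\infty(N^{-d}(s-v))
\]
is $o(1)$ if $\theta\ne0$, and is $\mu'_\infty*\mu''_\infty(N^{-d}s)+o(1)$ if $\theta=0$. This holds uniformly in $s$, by uniform continuity. Since $\mathcal A=\mathcal A'\mathcal A''$ and $\mu_\infty=\mu'_\infty*\mu''_\infty$, the stated lower bound follows. For the last assertion, scale the real zero of $\f$ into $(0,1)^n$ and choose $\omega$ positive at its coordinates. Then $\mu_\infty(0)>0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{waring}]
Let $\mathcal Z$ be the set of integers in question. Since $\Sing$ is bounded, has mean value $1$, and vanishes at the positive integers outside $\mathcal Z$, this set has positive lower density.

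By Euler's identity every solution of $\f(x)=s\ne0$ is nonsingular. So for each $p$ the compact sets $\{s\in\f(\U_p^n):\mu_p(s)\le\eps\}$ decrease to a subset of $\{0\}$ as $\eps\to0$. The upper density of the integers in them therefore tends to zero. As $\mu_p=1+O(p^{-3})$, the upper density of $\{s\in\mathcal Z:\Sing(s)\le\eps\}$ tends to zero as well.

Choose $x_0\in(0,1)^n$ with $\f(x_0)>0$, and $\omega$ positive on the segment from $x_0/2$ to $x_0$. Then $\mu_\infty\gg1$ on $[2^{-d}\f(x_0),\f(x_0)]$. The corollary follows from Theorem \ref{main}, with $N$ running over the powers of $2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{BH}]
The sum equals $\sum_s\vartheta(s)\M_{\p,s}(N)$, and by \eqref{l1} we may replace $\M$ by $\M^*$. By \eqref{series}, $\Sing$ is a uniform limit of periodic functions. So the prime number theorem for fixed progressions shows that the limit is
\[
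\prod_p\E_{s\in\U_p^r}\,\mu_p(s)\int_{(0,\infty)^r}\mu_\infty(t)\,dt .
\]
This is the stated constant, since $\mu_p$ is the density of the image under $\p$ of the uniform measure on $\U_p^n$.
\end{proof}

\section{Further remarks}

A quasi-polynomial rank is used only in \eqref{choice}. Every other step works with $\B(\p)\ge C'r^2d$ for an absolute constant $C'$. So any better bound in Lemma \ref{good}, which concerns only the sizes of the fibres of a polynomial map on integer points, carries over to all the results above. One expects a rank linear in $rd$ to be enough.

The exceptional set in Theorem \ref{main} cannot be removed by these arguments alone. The solutions of one equation $\p(x)=s$ should make up a proportion of about $N^{-D}$ of all points, and the entropy estimate does not see a set as small as this. To treat every $s$ for a general system with subexponential rank will need a further idea.

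\end{document}
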